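# CREEP OF A CONTINUOUS SOS-INTERFACE IN A RANDOM POTENTIAL IN DIMENSIONS $d\le 3$

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the Langevin dynamics of a continuous height interface over a $d$-dimensional lattice, driven by a constant force $f$ through a short-range Gaussian random potential. We prove that for $d\le3$, at every temperature and every nonzero strength of the disorder, an initially flat interface moves by at most $f^{-1/2}$ up to time $\exp(f^{-\mu})$, uniformly in the volume. This is the upper bound in the creep law, with a non-optimal exponent $\mu>0$. The proof shows that the disorder contains traps, that is, local heights which the interface avoids whatever its surroundings. A staircase potential with its steps inside the traps holds the interface back without ever acting on it.

## I. Introduction

A basic question about an interface in a random medium is whether it stays in place. In equilibrium, Bovier and Külske proved that an integer-valued interface is flat at weak disorder in dimensions $d\ge3$ [BoK1], and that it has no covariant Gibbs states in $d\le2$ [BoK2]. Külske [K] obtained flatness for continuous heights in a weakly perturbed periodic potential, and Bassan, Gilboa and Peled [BGP] for ground states of the disordered ferromagnet. In these stability results the interface is held by a periodic structure, and the disorder is a perturbation. When there is no periodic structure, the ground state is rough in $d\le3$, with power-law fluctuations, as shown by Dembin, Elboim, Hadas and Peled [DEHP].

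It has been predicted since the 1980s that the interface is then still stable in a dynamical sense, and that it is the disorder which holds it. Free energy barriers should grow as a power of the length scale [HH]. A small force $f$ should therefore produce only *creep*, at a velocity of order $\exp(-f^{-\mu})$ [IV], [N], [CGL]. This has been observed for magnetic domain walls [LFC].

The rigorous work closest to this prediction concerns pinning at zero temperature, see [DDS], [BT]. There it suffices to find a stationary supersolution. At positive temperature every finite barrier is eventually crossed, so one needs barriers of diverging height that block the whole interface at once. To our knowledge it was not even known that the velocity is $o(f)$. In this paper we prove a stretched exponential bound.

We use the Hamiltonian of [K] with the potential of [DEHP]. For a finite set $A\subset\mathbb Z^d$ and a boundary condition $\tau$ on its outer boundary $\partial A$, put
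$$
\mathcal H_A^\tau(\varphi)=\frac12\sum_{\substack{x\sim y\\ \{x,y\}\cap A\neq\emptyset}}(\varphi_x-\varphi_y)^2+\sum_{x\in A}V_x(\varphi_x),\qquad \varphi=\tau\text{ on }\partial A, \tag{1.1}
$$
$$
V_x(u)=\int b(u-y)\,W_x(dy). \tag{1.2}
$$
The $W_x$ are independent white noises on $\mathbb R$. The kernel $b\ge0$ is smooth, compactly supported and not identically zero. We write $\mu_A^\tau=e^{-\mathcal H_A^\tau}d\varphi/Z_A^\tau$ for the Gibbs measure and $F_A^\tau=-\log Z_A^\tau$ for the free energy. On the torus $(\mathbb Z/N\mathbb Z)^d$ the driven dynamics is
$$
d\varphi_x=\big(\Delta\varphi_x-V_x'(\varphi_x)+f\big)dt+\sqrt2\,dB_x,\qquad\varphi(0)=0, \tag{1.3}
$$
with independent Brownian motions $B_x$. Any other temperature or coupling constant is reduced to (1.3) by rescaling heights and time, which changes $b$. No condition is imposed on the size of $b$.

**Theorem 1:** *Let $d\le3$. There are $\mu=\mu(d)>0$ and $f_0=f_0(d,b)>0$ such that the following holds. Let $0<\bar f\le f_0$, $|f|\le\bar f$, $N\ge1/\bar f$ and $\bar T=\exp(\bar f^{-\mu})$.*

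*(i) For every site $x$,*
$$
\mathbb P\Big[\sup_{t\le\bar T}|\varphi_x(t)|>\bar f^{-1/2}\Big]\le1/\bar T. \tag{1.4}
$$

*(ii) If in addition $N\le\bar T^{1/4}$, then almost surely*
$$
\limsup_{t\to\infty}\frac1t\max_x\varphi_x(t)\le\exp\big(-\tfrac12\bar f^{-\mu}\big). \tag{1.5}
$$

**Remark:** For $f=0$, (1.4) says that the displacement at time $t$ is at most $(\log t)^C$ with high probability, uniformly in large volumes. So the roughness of [DEHP] develops only logarithmically in time, as predicted in [HH].

**Remark:** The theorem stops short of the full creep law. Our $\mu$ is much smaller than the predicted $(d-2+2\zeta)/(2-\zeta)$, where $\zeta$ is the roughness exponent, and we prove no lower bound on the velocity. The bound (1.4) is uniform in the volume, but the limit $t\to\infty$ is treated only for volumes up to stretched exponential size. The proof uses invariance of the law of $V$ under all real shifts, so it does not cover the periodic potential of [K].

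Theorem 1 rests on a static statement. Put $\Lambda(x,r)=\{y\in\mathbb Z^d:|y-x|_\infty\le r\}$ and $\Lambda_r=\Lambda(0,r)$.

**Theorem 2:** *Let $d\le3$. There is an integer $C_*=C_*(d)$ such that, for all large integers $G$ and $\ell=G^{C_*}$, the following holds with probability at least $1-e^{-G/2}$. There is a smooth bounded function $U$ on $\mathbb R^{\Lambda_\ell}$ such that the probability measure $\nu\propto e^{-U}\mu^0_{\Lambda_\ell}$ gives mass at least $1-e^{-G/2}$ to the configurations $\varphi$ for which*
$$
\min\varphi\ge-\ell^{0.81},\qquad\varphi_0\le-2\ell^{0.79},\qquad\nabla U(\psi)=0\ \text{ whenever }|\psi-\varphi|_\infty\le1. \tag{1.6}
$$

Equilibrium heights in $\Lambda_\ell$ are at most of order $\ell^{3/4}$, up to logarithms. So $U$ pulls the interface far out of equilibrium, although it exerts no force on the configurations that occur. The measure $\nu$ is therefore metastable for the true dynamics.

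Here is how $U$ is found. The exponent $\zeta$ is unknown, so we first select a length $L$ and a height $h$ at which the true fluctuations behave regularly. The free energy is a concave function of the noise. This forces, with only polynomially small probability, a window of heights whose free energy is lower than usual by a large multiple of the elastic energy $h^2L^{d-2}$. An interface just below such a window would fall into it, so these heights are avoided. A regularity estimate makes this uniform in the boundary condition. Finally, $U$ is a staircase approximation to a linear potential, with all its steps at avoided heights.

Several tools are borrowed. The shift identity (2.1) and Lemma 2.1 are positive temperature versions of arguments in [DEHP]. Lemma 2.2 is an iteration of the kind used in homogenization [AL], [AS]. The use of Ehrhard's inequality on the scale of the actual fluctuations follows Paouris and Valettas [PV]. Blocking an interface by a comparison object built on sparse obstacles goes back to [DDS].

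Chapter II contains the a priori estimates and the regularity lemma. In Chapter III we construct the traps (Proposition 1). Theorem 2 is proved in Chapter IV, and Theorem 1 in Chapter V.

## II. Shifts, comparison and regularity

Constants $c,C$ may depend on $d$ and $b$. Those appearing as powers of $G$, $L$ or $\ell$ depend only on $d$. We fix
$$
\gamma=\frac{4-d}5-\frac1{100},\qquad p=100 .
$$

For a function $s$ put $V^s_x(u)=V_x(u+s_x)$. This potential has the same law as $V$. If $s$ vanishes outside $A$, a change of variables gives
$$
\mu_A^\tau\big(e^{\langle\nabla\varphi,\nabla s\rangle}\big)=\exp\big(\tfrac12|\nabla s|^2+F_A^\tau(V)-F_A^\tau(V^s)\big). \tag{2.1}
$$
Suppose that $s_0$ vanishes outside $A$, and put $\sigma^2=|\nabla s_0|^2$ and $s=ts_0/\sigma^2$ with $t>0$. Markov's inequality then gives
$$
\mu_A^0\big(\langle\nabla\varphi,\nabla s_0\rangle\ge t\big)\le\exp\Big(-\frac{t^2}{2\sigma^2}+F^0_A(V)-F^0_A(V^s)\Big). \tag{2.2}
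$$
The free energy is a $\|b\|_2|A|^{1/2}$-Lipschitz function of the noise. By Gaussian concentration,
$$
\mathbb P\big[|F^0_A(V)-F^0_A(V^s)|\ge v|A|^{1/2}\big]\le Ce^{-cv^2}. \tag{2.3}
$$

Define the *width* of $\Lambda_r$ at level $\Gamma$ by
$$
D_r(\Gamma)=\inf\big\{t:\ \mu^0_{\Lambda_r}(\max|\varphi|>t)\le e^{-\Gamma}\big\}.
$$
For a force field $g$ let $\mu_A^{\tau,g}\propto e^{\langle g,\varphi\rangle}\mu_A^\tau$, and let $u$ solve $-\Delta u=g$ in $A$, $u=\tau$ on $\partial A$. Under $\mu_A^{\tau,g}$, the field $\varphi-u$ has the law $\mu_A^0$ for the potential $V^u$. When $A$ is a cube of radius $r$, we define the width of $\mu_A^{\tau,g}$ as above, with $\varphi-u$ in place of $\varphi$. For deterministic $\tau$ and $g$ it has the law of $D_r(\Gamma)$.

We use the Holley–Preston criterion [Pr]: if two densities satisfy $p_1(\varphi\wedge\psi)p_2(\varphi\vee\psi)\ge p_1(\varphi)p_2(\psi)$, then the first is stochastically smaller than the second. Since (1.1) is submodular, this gives the following.

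**Comparison principle.** *If $\tau\le\tau'$ and $|\partial_xU|\le\kappa$ for all $x$, then the normalization of $e^{-U}\mu_A^\tau$ is stochastically smaller than $\mu_A^{\tau',\kappa}$. The symmetric lower bound also holds.*

**Lemma 2.1:** *Let $\Gamma$ be large.*

*(a) For $r,v\ge1$ we have $\mathbb P[D_r(\Gamma)>v\Gamma r^{0.76}]\le e^{-v\Gamma}$.*

*(b) For large $r$ we have $\mathbb P[D_r(\Gamma)\ge cr^{(4-d)/5}]\ge1/10$.*

**Proof:** (a) Apply (2.2) with $s_0=\pm(-\Delta_{\Lambda_r})^{-1}\delta_x$ and $t=v\Gamma r^{0.76}$. Then $\langle\nabla\varphi,\nabla s_0\rangle=\pm\varphi_x$ and $\sigma^2\le Cr^{(3-d)/2}$, so $t^2/\sigma^2\ge cv^2\Gamma^2r^{0.02+d/2}$. By (2.3), the free energy difference is at most $t^2/(4\sigma^2)$ for all $x$ and both signs, except with probability $Cr^d\exp(-cv^4\Gamma^4r^{0.04})$. Summing (2.2) over $x$ and the signs gives the claim.

(b) Put $t=c_0r^{(4-d)/5}$ and suppose that $\mathbb P[D_r(\Gamma)<t]\ge0.9$. Choose a constant force $g\le Ct/r^2$ such that $u=(-\Delta_{\Lambda_r})^{-1}g$ has maximum $3t$. Add $-gy1_{|y|\le5t}\,dy/\int b$ to each $W_x$, $x\in\Lambda_r$, and call the new potential $\tilde V$.

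The squared Cameron–Martin norm of this shift is at most $Cg^2t^3r^d\le Cc_0^5$. For small $c_0$, the laws of $V$ and $\tilde V$ are therefore within $0.1$ in total variation. Hence, with positive probability, both of the following hold:

- the Gibbs measure of $\tilde V$ gives mass more than $1/2$ to $\{\max|\varphi|\le t\}$;
- the measure $\mu^{0,g}_{\Lambda_r}$ gives mass more than $1/2$ to $\{\max|\varphi-u|\le t\}$.

These two sets are disjoint and lie in $\{\max|\varphi|\le4t\}$, where the two measures are proportional. This is a contradiction. $\diamondsuit$

The widths control deterministic boundary conditions. The next lemma controls all boundary conditions simultaneously.

**Lemma 2.2:** *There is $\theta=\theta(d)\in(0,1/10)$ with the following property. Let $z\in\mathbb Z^d$, $r\ge1$, $k\in\mathbb R$, $\Omega,\Gamma>0$ and $0\le\kappa\le c\Omega/r^2$. Put $\rho_j=\theta^jr$. Outside an event of probability at most*
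$$
C\sum_{j\ge0:\ \rho_{j+1}\ge1}\theta^{-j(d+1)}\,\mathbb P\big[D_{\rho_j/2}(\Gamma)\ge c\,\Omega\,\theta^{j\gamma/2}\big] \tag{2.4}
$$
*the following holds for every $A\supset\Lambda(z,r)$, every $\tau$ and every $U$ with $|\partial_xU|\le\kappa$. Apart from a set of mass at most $Cr^{d+1}e^{-\Gamma}$ under $\nu\propto e^{-U}\mu_A^\tau$, each configuration with $|\varphi-k|\le\Omega$ on $\Lambda(z,r)$ satisfies*
$$
\operatorname*{osc}_{\Lambda(x,\rho_{j+1})}\varphi\le\frac{\theta^{0.9}}4\max\Big\{\operatorname*{osc}_{\Lambda(x,\rho_j)}\varphi,\ \Omega\,\theta^{j\gamma/2}\Big\} \tag{2.5}
$$
*for all $j\ge0$ and all $x$ with $\Lambda(x,\rho_j)\subset\Lambda(z,r)$.*

Using (2.5) only for indices $j\ge i$, one obtains by iteration
$$
M\ge\max\Big\{\operatorname*{osc}_{\Lambda(x,\rho_i)}\varphi,\ \Omega\theta^{i\gamma/2}\Big\}\quad\Longrightarrow\quad\operatorname*{osc}_{\Lambda(x,\rho_{i+l})}\varphi\le M\theta^{l\gamma/2}\ \ \text{for all }l\ge0. \tag{2.6}
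$$

**Proof:** Fix $l$ with $\theta^{l\gamma/2}\le\theta$. We first describe a family of test problems, for each $j$ with $\rho_{j+1}\ge1$.

The domains are the cubes $A'=\Lambda(x',\rho_j/2)$ with $x'\in\lceil\rho_{j+1}\rceil\mathbb Z^d$ and $A'\cup\partial A'\subset\Lambda(z,r)$. Divide $\partial A'$ into at most $C(\theta)$ pieces, each contained in a cube $\Lambda(y,\rho_{j+1+l})$ with $y\in\partial A'$. Let $M'$ be a power of two in $[\Omega\theta^{j\gamma/2},4\Omega]$. The boundary conditions $\tau'$ are those that are constant on the pieces, take values in $k+\theta M'\mathbb Z$, and satisfy $\operatorname{osc}\tau'\le4M'$ and $|\tau'-k|\le5\Omega$. There are at most $C\theta^{-j(d+1)}$ triples $(A',M',\tau')$.

We require that the widths of all the measures $\mu_{A'}^{\tau',\pm\kappa}$ be at most $\theta M'/2$. This fails with probability at most (2.4). Let $\bar\tau'$ denote the harmonic extension of $\tau'$. The force $\kappa$ displaces it by at most $C\kappa\rho_j^2\le\theta M'/2$. Conditioning on the configuration outside $A'$ and using the comparison principle, we find
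$$
\nu\big(\varphi\le\tau'\text{ on }\partial A',\ \varphi>\bar\tau'+\theta M'\text{ somewhere in }A'\big)\le e^{-\Gamma},
$$
and likewise from below. We remove all these events. Their total mass is at most $Cr^{d+1}e^{-\Gamma}$.

For a remaining configuration we prove (2.5) by downward induction on $j$. It is trivial if $\rho_{j+1}<1$. Otherwise let $M$ be the maximum in (2.5). Choose $M'\in[M,2M)$, and a grid point $x'$ within $\rho_{j+1}$ of $x$.

For $y\in\partial A'$ we have $\Lambda(y,\rho_{j+1})\subset\Lambda(x,\rho_j)$. By the induction hypothesis, (2.6) applies with $i=j+1$. So $\varphi$ varies by at most $\theta M$ on each piece. Hence there are test boundary conditions with $\tau^-\le\varphi\le\tau^+$ on $\partial A'$ and $\tau^+-\tau^-\le3\theta M'$. It follows that $|\varphi-\bar\tau^+|\le4\theta M'$ in $A'$.

By the interior gradient estimate for discrete harmonic functions, $\bar\tau^+$ varies by at most $C\theta M'$ on $\Lambda(x,\rho_{j+1})$. The left side of (2.5) is thus at most $C'\theta M$, with $C'$ independent of $\theta$. We choose $\theta$ so that $C'\theta\le\theta^{0.9}/4$. $\diamondsuit$

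## III. Traps in the random potential

Let $G$ be a large integer. We begin by selecting the scales. Put
$$
n_\Gamma(r)=\sup_{t>0}t\,\mathbb P[D_r(\Gamma)\ge t]^{1/p},\qquad w(r)=r^\gamma\max(1,r/G^{400})^{0.8-\gamma},
$$
and consider the ratio $n_\Gamma(r)/(\Gamma^2w(r))$ for $r\in\mathbb N$ and $\Gamma\in\{G,2G,4G,\dots\}$.

By Lemma 2.1(b), the ratio exceeds $1$ at $\Gamma=G$, $r=G^{400}$. By Lemma 2.1(a), $n_\Gamma(r)\le C\Gamma r^{0.76}$. So the ratio attains its maximum at a pair, from now on called $(\Gamma,L)$, with
$$
G\le\Gamma\le G^C,\qquad cG\le L\le G^C,\qquad n_\Gamma(L)\ge\Gamma^2L^\gamma .
$$

Choose $h$ such that $q:=\mathbb P[D_L(\Gamma)\ge h]$ satisfies $hq^{1/p}\ge n_\Gamma(L)/2$. Lemma 2.1(a) then forces $h\le2\Gamma L^{0.76}$. Since $2\gamma+d-2>0$, we obtain
$$
\tfrac12\Gamma^2L^\gamma\le h\le2\Gamma L^{0.76},\qquad q\ge G^{-C},\qquad J:=h^2L^{d-2}\ge\Gamma^4/4. \tag{3.1}
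$$
Maximality gives, for all $r\ge1$ and $t>0$,
$$
\mathbb P[D_r(2\Gamma)\ge t]\le q\Big(\frac{8h\,\omega(r/L)}t\Big)^p,\qquad\omega(v)=\max(v^\gamma,v^{0.8}). \tag{3.2}
$$
Note that $\omega(vv')\le\omega(v)v'^\gamma$ for $v'\le1$, and that $\gamma p/2>d+1$. Therefore, at level $2\Gamma$, the sum (2.4) is at most
$$
Cq\,\big(h\,\omega(r/L)/\Omega\big)^p. \tag{3.3}
$$
In the rest of this chapter widths are taken at level $2\Gamma$, unless indicated otherwise.

We first show that the noise well inside $\Lambda_L$ makes the free energy fluctuate on the scale $J$. Write $F=F^0_{\Lambda_L}$.

**Lemma 3.1:** *There are $\varepsilon,c_1>0$, depending only on $d$, and a deterministic function $s$ supported in $Q:=\Lambda_{(1-\varepsilon)L}$, such that*
$$
\mathbb P[F(V)-F(V^s)\ge c_1J]\ge c_1q.
$$

**Proof:** We impose three conditions on the disorder, each of which fails with probability at most $q/4$. Each yields a property of all configurations outside a set of $\mu^0_{\Lambda_L}$-mass at most $L^Ce^{-2\Gamma}$.

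(i) We require $D_L(2\Gamma)\le10h$. Then $|\varphi|\le10h$.

(ii) Let $\delta>0$ be small, with $\delta L$ an integer. Consider the cubes $A'\subset\Lambda_L$ of radius $\delta L$ whose centers are obtained by projecting a grid of mesh about $\delta L/4$ coordinatewise onto $\Lambda_{(1-\delta)L}$. Let $\tau'$ be $10h$ on $\partial A'\cap\Lambda_L$ and zero on the rest of $\partial A'$. We require that all $\mu_{A'}^{\pm\tau'}$ have width at most $h/20$. By (3.2), this fails with probability at most $Cq\delta^{\gamma p-d}\le q/4$.

Let $\varepsilon\ll\delta$, and let $x$ be within $4\varepsilon L$ of $\Lambda_L^c$. Then $x$ lies in one of these cubes, within $4\varepsilon L$ of a face where $\tau'=0$ and at distance at least $\delta L/2$ from the faces where $\tau'\neq0$. The gambler's ruin estimate gives $\bar\tau'(x)\le Ch\varepsilon/\delta$. By the comparison principle, $|\varphi_x|\le h/10$ for all such $x$.

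(iii) We apply Lemma 2.2 with $r=\varepsilon L$, $k=\kappa=0$ and $\Omega=10h$, at the points of a grid of mesh about $\varepsilon L/2$ in $\Lambda_{(1-2\varepsilon)L}$. By (3.3), this fails with probability at most $Cq\varepsilon^{\gamma p-d}\le q/4$. By (2.6) with $i=1$, there is $c'\in(0,\varepsilon)$ such that $\varphi$ varies by at most $h/10$ on $\Lambda(x,c'L)$, for every $x$ at distance more than $4\varepsilon L$ from $\Lambda_L^c$.

With probability at least $q/4$, these conditions hold together with $D_L(\Gamma)\ge h$. The set $\{\max|\varphi|>h/2\}$ then has mass more than $e^{-\Gamma}$, and the exceptional sets remove at most half of this. Each remaining configuration satisfies $|\varphi|\le h/10$ on $\partial Q$. It also has constant sign, with $|\varphi|\ge2h/5$, on a cube $Q'\subset Q$ of radius $cL$. We can take $Q'$ from a fixed family of at most $C$ cubes.

Let $s_0=\pm(-\Delta_Q)^{-1}1_{Q'}/|Q'|$. Then $|\nabla s_0|^2\le CL^{2-d}$. Up to the sign, $\langle\nabla\varphi,\nabla s_0\rangle$ is the average of $\varphi$ over $Q'$ minus a convex combination of its values on $\partial Q$. So for one of the at most $2C$ choices of $s_0$,
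$$
\mu^0_{\Lambda_L}\big(\langle\nabla\varphi,\nabla s_0\rangle\ge h/4\big)\ge ce^{-\Gamma}.
$$
By (2.2) and (3.1), the corresponding $s$ satisfies $F(V)-F(V^s)\ge cJ-2\Gamma\ge cJ/2$. One fixed choice works with probability at least $cq$. $\diamondsuit$

We now define the traps. With a large constant $K$, to be fixed below, put
$$
r_j=4L\theta^{-j},\qquad\Omega_j=Kh\,\theta^{-0.9j}\qquad(j\ge0).
$$
Let $L'$ be the first $r_j$ that is at least $(\Gamma L)^{12}$, and let $\Omega'$ be the corresponding $\Omega_j$. The local height near $z$ is measured by the smooth function
$$
X_z(\varphi)=\log\sum_{x\in z+Q}e^{\varphi_x},\qquad 0\le X_z-\max_{z+Q}\varphi\le d\log(3L).
$$

**Definition:** *The pair $(z,k)\in\mathbb Z^d\times\mathbb R$ is a **trap** if, for every boundary condition $\tau$,*
$$
\mu^\tau_{\Lambda(z,L')}\big(|X_z-k|\le2,\ \ |\varphi-k|\le\Omega'\text{ on }\Lambda(z,L')\big)\le e^{-G}. \tag{3.4}
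$$

This property depends only on the potentials at the sites of $\Lambda(z,L')$. Its probability does not depend on $(z,k)$.

**Proposition 1:** *For a suitable $K=K(d)$ there is $C_1=C_1(d)$ such that, for large $G$, each pair is a trap with probability at least $G^{-C_1}$.*

**Proof:** We take $z=0$ and proceed in four steps.

**(i) Deep windows.** By (3.2) there is a constant $K_0$ with $\mathbb P[D_L(2\Gamma)>K_0h]\le c_1q/1000$. Let $Z^c=e^{-F^c}$ be the partition function in $\Lambda_L$, with zero boundary condition, restricted to $\{\max|\varphi|\le K_0h\}$. We have $Z^c\le Z^0_{\Lambda_L}$ always, and $Z^0_{\Lambda_L}\le2Z^c$ when $D_L(2\Gamma)\le K_0h$. Lemma 3.1 therefore gives
$$
\mathbb P[F^c(V)-F^c(V^s)\ge c_1J/2]\ge c_1q/2.
$$

Let $\mathcal O$ be the $\sigma$-algebra of the noise outside the window $Q\times[-(K_0+1)h,(K_0+1)h]$. Since $h$ exceeds the range of $b$, the conditional law of $F^c$ given $\mathcal O$ depends only on the noise at sites outside $Q$. Let $m$ be its median. The potentials $V$ and $V^s$ agree outside $Q$ and have the same conditional law given the noise there. Hence $\mathbb P[|F^c-m|\ge c_1J/4]\ge c_1q/4$. So on an $\mathcal O$-measurable event $\mathcal E$ of probability at least $c_1q/8$,
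$$
\mathbb P\big[|F^c-m|\ge c_1J/4\ \big|\ \mathcal O\big]\ge c_1q/8.
$$

Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [E] implies that, for a continuous convex function $Y$ of a Gaussian field, $\psi(t)=\Phi^{-1}(\mathbb P[Y\le t])$ is concave. We apply this conditionally on $\mathcal O$ to $Y=-F^c$.

Put $q'=c_1q/16$. On $\mathcal E$ there is $t_1\in\{-m,\,-m-c_1J/4\}$ such that both $\{Y\le t_1\}$ and $\{Y\ge t_1+c_1J/4\}$ have conditional probability at least $q'$. With $\lambda=\Phi^{-1}(1-q')\le C\sqrt{\log G}$, we have $\psi(t_1)\ge-\lambda$ and $\psi(t_1+c_1J/8)\le\lambda$. Concavity gives $\psi(t_1+nc_1J/8)\le2n\lambda$ for $n\ge1$. Thus for every constant $a>0$, on $\mathcal E$,
$$
\mathbb P[F^c\le m-aJ\mid\mathcal O]\ge G^{-C(a)}. \tag{3.5}
$$

**(ii) Coupling with a typical potential.** Put
$$
y=-(K_0+2)h,\qquad k=y-h,\qquad\tau_0=k-Kh.
$$
The noise in the window does not affect $V_x(u)$ if $x\notin Q$ or $u\le y$.

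Fix a smooth function $\chi$ on $\mathbb R^d$, supported in $\{1-\varepsilon<|x|_\infty<3\}$ and equal to one near $\{|x|_\infty=1\}$. Put $s_1(x)=(2Kh-k)\chi(x/L)$. We call a potential *typical* if:

- the conclusion of Lemma 2.2 holds for $z=0$, $\kappa=0$, this $k$, and $(r,\Omega)=(r_j,\Omega_j)$, for all $j\ge1$ with $r_j\le L'$;
- $D_L(2\Gamma)\le K_0h$;
- the measures $\mu_{\Lambda_{3L}}^{\tau_0}$ and $\mu_{\Lambda_{3L}}^{\tau_0,-\Delta s_1}$ have width at most $Kh$.

By (3.2) and (3.3), the first and third conditions fail with probability at most $CqK^{-p}\sum_{j\ge0}\theta^{0.1jp}$. We fix $K\ge1$ so large that the total probability of failure is at most $c_1q/500$. Then there is an $\mathcal O$-measurable event $\mathcal E'\subset\mathcal E$, of probability at least $c_1q/10$, on which the potential is typical with conditional probability at least $0.9$.

Since $b\ge0$, the part of $V$ generated by the noise in the window has nonnegative covariances. It is therefore positively associated [Pi]. The event in (3.5) is decreasing, so conditioning on it makes this field stochastically smaller. By Strassen's theorem [S], given $\mathcal O$ we can couple two potentials so that $V\le V'$ everywhere. Here $V$ is conditioned on the event in (3.5), and $V'$ is not conditioned further. They agree for $x\notin Q$ and for $u\le y$.

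On $\mathcal E'$, with conditional probability at least $0.4$,
$$
V'\text{ is typical and }F^c(V')\ge m\ge F^c(V)+aJ. \tag{3.6}
$$
It suffices to show that, for a suitable constant $a$, (3.6) makes $(0,k)$ a trap for $V$.

**(iii) The interface falls into the window.** Let $\mathcal L=\{\varphi\le y\text{ on }Q\}$. On this set the Boltzmann weights for $V$ and $V'$ coincide. We claim that
$$
\mu^\tau_{\Lambda_{3L}}[V](\mathcal L)\le e^{-2\Gamma}\qquad\text{for all }\tau\ge\tau_0. \tag{3.7}
$$
Since $\mathcal L$ is decreasing, we may take $\tau=\tau_0$. Write $\mu$ and $\mu'$ for the resulting measures with potentials $V$ and $V'$. Put $\mathcal A=\mathcal L\cap\{\varphi\ge0\text{ on }\partial\Lambda_L\}$. Conditioning on the configuration outside $\Lambda_L$, and using monotonicity and (3.6), we get
$$
\mu(\mathcal A)\le\mu^0_{\Lambda_L}[V](\mathcal L)\le\frac{Z^0_{\Lambda_L}(V')}{Z^c(V)}\le2e^{-aJ}.
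$$

Next we bound $\mu'(\mathcal A)$ from below. The set $\mathcal A$ contains $\mathcal A_1=\{\max|\varphi-\tau_0-s_1|\le Kh\}$. The measure $\mu'$ tilted by $e^{\langle\nabla\varphi,\nabla s_1\rangle}$ is $\mu_{\Lambda_{3L}}^{\tau_0,-\Delta s_1}[V']$, and it gives mass at least $1/2$ to $\mathcal A_1$. The measure $\mu'$ itself gives mass at least $1/2$ to $\{\max|\varphi-\tau_0|\le Kh\}$. On both sets,
$$
|\langle\nabla\varphi,\nabla s_1\rangle|\le|\nabla s_1|^2+Kh\|\Delta s_1\|_1\le C_2J,
$$
where $C_2$ does not depend on $a$. Hence $\mu'(\mathcal A)\ge\frac14e^{-2C_2J}$, and
$$
\mu(\mathcal L)=\mu(\mathcal A)\,\frac{\mu'(\mathcal L)}{\mu'(\mathcal A)}\le8e^{(2C_2-a)J}.
$$
Taking $a=2C_2+1$ and using (3.1) proves (3.7).

**(iv) Arbitrary surroundings.** Let $E$ be the event in (3.4), and note that $E\subset\mathcal L$. Split it into
$$
E_1=E\cap\{\varphi\ge\tau_0\text{ on }\partial\Lambda_{3L}\},\qquad E_2=E\setminus E_1.
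$$
By (3.7), $\mu^\tau_{\Lambda_{L'}}[V](E_1)\le e^{-2\Gamma}$.

The weights for $V$ and $V'$ agree on $E_2$, and the partition function for $V$ is the larger one. Hence $\mu^\tau_{\Lambda_{L'}}[V](E_2)\le\mu^\tau_{\Lambda_{L'}}[V'](E_2)$.

Consider a configuration in $E$ outside the exceptional sets of Lemma 2.2 for $V'$. If $|\varphi-k|\le\Omega_j$ on $\Lambda_{r_j}$, then (2.5), applied with index zero, bounds the oscillation on $\Lambda_{r_{j-1}}$ by $\Omega_{j-1}/2$. Since $|\max_Q\varphi-k|\le h/2$, it follows that $|\varphi-k|\le\Omega_{j-1}$ there. Descending from $L'$, we reach $|\varphi-k|\le Kh$ on $\Lambda_{4L}$. So the configuration lies in $E_1$.

Thus $E_2$ is contained in the exceptional sets, whose mass is at most $G^Ce^{-2\Gamma}$. This proves (3.4). The probability of a trap is at least $(c_1q/10)\cdot G^{-C(a)}\cdot0.4$, which is at least $G^{-C_1}$. $\diamondsuit$

## IV. Proof of Theorem 2

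Choose an integer $R\le G^C$ such that a cube of side $R$ contains $G^{C_1+1}$ disjoint translates of $\Lambda_{L'}$. Choose $C_*$ so that $\ell=G^{C_*}$ satisfies $R^d\le\ell^{0.001}$. Put
$$
\eta=\ell^{-1.2},\qquad\kappa=\ell^{-1.195}.
$$
In this chapter, *negligible* means of probability, or of mass, at most $\ell^Ce^{-G}$. Widths are taken at level $G$.

**(i) Regularity under small forces.** Let $\mathcal R$ be the set of configurations with $\max|\varphi|\le\ell^{0.81}$ and
$$
\operatorname*{osc}_{\Lambda(z,r_j)}\varphi\le\Omega_j/2\qquad\text{for all }z\in\Lambda_{\ell/2}\text{ and }L'\le r_j\le\ell/4. \tag{4.1}
$$
We claim that, outside a negligible set of potentials, $\mathcal R^c$ is negligible under every measure $\nu\propto e^{-U}\mu^0_{\Lambda_\ell}$ with $|\partial_xU|\le\kappa$.

The comparison principle and Lemma 2.1(a) give $\max|\varphi|\le C\kappa\ell^2+G\ell^{0.76}\le\ell^{0.81}$. This implies (4.1) for the largest $j$, because then $\Omega_j\ge c(\ell/L)^{0.9}$.

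For $L'\le r_j\le\ell/4$ we have $\Omega_j\ge(r_j/4L)^{0.9}$ and $r_j\ge(\Gamma L)^{12}$. Therefore
$$
\kappa r_j^2+Gr_j^{0.76}=o(\Omega_j)\qquad\text{as }G\to\infty.
$$
So Lemma 2.2 applies with $(r,\Omega)=(r_j,\Omega_j)$, and (2.4) is negligible by Lemma 2.1(a). We apply it for all $z\in\Lambda_{\ell/2}$, all such $j$ and all integers $|k|\le\ell$. Then (4.1) passes from $j$ to $j-1$ by (2.5). This proves the claim.

By (3.1), $\Omega_j\le C\Gamma r_j^{0.9}\le\theta r_j$ for $r_j\ge L'$. So on $\mathcal R$,
$$
\operatorname*{osc}_{\Lambda(z,r)}\varphi\le r\qquad\text{for }z\in\Lambda_{\ell/2},\ L'\le r\le\sqrt\ell. \tag{4.2}
$$

**(ii) The staircase.** Let $I$ be a union of disjoint cubes of side $R$, called cells, with $\Lambda_{\ell/4}\subset I\subset\Lambda_{\ell/2}$. In each cell fix $G^{C_1+1}$ disjoint translates of $\Lambda_{L'}$. Their trap events are independent. By Proposition 1, outside a negligible event, for each cell $P$ and each integer $|k|\le\ell^{0.9}$ one of these translates has a center $z(P,k)$ such that $(z(P,k),k)$ is a trap.

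Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$
U(\varphi)=\eta R^d\sum_P\ \sum_{|k|\le\ell^{0.9}}\Theta\big(X_{z(P,k)}(\varphi)-k\big). \tag{4.3}
$$
At most one term contributes to a given derivative $\partial_xU$. Hence $0\le\partial_xU\le C\eta R^d\le\kappa$, and step (i) applies to $\nu\propto e^{-U}\mu^0_{\Lambda_\ell}$.

Fix $P$ and $k$, and put $z=z(P,k)$. The terms of $U$ that depend on the heights in $\Lambda(z,L')$ vary in total by at most $3\eta R^d\ell^{0.9}\le1$. So the conditional law of $\nu$ in this box has density at most $e$ with respect to a Gibbs measure $\mu^\tau_{\Lambda(z,L')}$.

On $\mathcal R$, the inequality $|X_z-k|\le2$ implies $|\varphi-k|\le\Omega'$ on this box. By (3.4), the event $\{|X_z-k|\le2\}$ is therefore negligible under $\nu$, and so is the union of these events over $P$ and $k$. Since $X_z$ is $1$-Lipschitz for the maximum norm, the third property in (1.6) holds outside this union. The first property is part of the definition of $\mathcal R$.

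**(iii) The staircase pulls the interface down.** On $\mathcal R$, (4.2) shows that each $X_{z(P,k)}$ is within $2R$ of every height in $P$. Hence, on $\mathcal R$,
$$
U(\varphi)=\eta\sum_{x\in I}\varphi_x+\text{const}+O(\eta R\ell^d).
$$
Let $\nu_{\rm lin}=\mu_{\Lambda_\ell}^{0,-\eta1_I}$. Step (i) also applies to this measure, so $\nu_{\rm lin}(\mathcal R)\ge1/2$. For every event $E$ we obtain
$$
\nu(E\cap\mathcal R)\le2\exp(\ell^{d-1.19})\,\nu_{\rm lin}(E). \tag{4.4}
$$

Let $u=(-\Delta_{\Lambda_\ell})^{-1}\eta1_I$. Then $u\ge c\ell^{0.8}$ on $\Lambda_{\sqrt\ell}$. Under $\nu_{\rm lin}$, the field $\varphi+u$ has the law $\mu^0_{\Lambda_\ell}$ for the potential $V^{-u}$.

Let $E$ be the event that the average of $\varphi+u$ over $\Lambda_{\sqrt\ell}$ is at least $t=\ell^{0.78}$. We apply (2.2) with $s_0=(-\Delta_{\Lambda_\ell})^{-1}1_{\Lambda_{\sqrt\ell}}/|\Lambda_{\sqrt\ell}|$. The standard Green function bounds give
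$$
\sigma^2\le C\ell,\quad C\log\ell,\quad C\ell^{-1/2}\qquad\text{for }d=1,2,3.
$$
So $t^2/\sigma^2$ is at least $c\ell^{0.56}$, $c\ell^{1.5}$ and $c\ell^{2.06}$, respectively. By (2.3), the free energy difference in (2.2) is at most $G\ell^{d/2}$ outside a negligible event. In each dimension $t^2/\sigma^2$ exceeds both this bound and $\ell^{d-1.19}$ by a power of $\ell$.

By (4.4), $E\cap\mathcal R$ is therefore negligible under $\nu$. On $\mathcal R\setminus E$, (4.2) gives
$$
\varphi_0\le-c\ell^{0.8}+\ell^{0.78}+\sqrt\ell\le-2\ell^{0.79}.
$$
Since $\ell^Ce^{-G}\le e^{-G/2}$ for large $G$, Theorem 2 follows. $\diamondsuit$

## V. Proof of Theorem 1

Let $G$ be the largest integer for which $\ell=G^{C_*}$ satisfies $\bar f(\ell+1)^2\le1$, and put $T=e^{G/100}$. With $\mu=1/(3C_*)$ we have $\bar T\le T/10$ for small $\bar f$. Reflecting the heights replaces $b$ by another admissible kernel and $f$ by $-f$. So it suffices to bound $\varphi_0$ from above.

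**(i) One box.** Fix a site $z$ and a number $y$. We claim that, except with probability $\ell^CTe^{-G/2}$, there is a solution $\psi$ of the equation in (1.3) on $\Lambda(z,\ell)\times[0,T]$, with boundary value $y$ and the given Brownian motions, such that
$$
\psi(0)\ge y-\ell^{0.82},\qquad\sup_{t\le T}\psi_z(t)\le y+1-\ell^{0.79}. \tag{5.1}
$$

Take $z=0$, and let $u=(-\Delta_{\Lambda_\ell})^{-1}f$, so that $|u|\le1$. Writing $\psi=y+u+\xi$, we need $\xi$ to solve the equation without force, with zero boundary condition and potential $V^{y+u}$.

Apply Theorem 2 to this potential. Let $\xi$ be the Langevin diffusion for $\mathcal H^0_{\Lambda_\ell}+U$, started from $\nu$ independently of the Brownian motions. It is stationary and reversible. It solves the required equation until it meets the set
$$
\mathcal K=\{\nabla U\ne0\}\cup\{\xi_0\ge-\ell^{0.79}\}.
$$

By (1.6), the unit neighborhood of $\mathcal K$ in the maximum norm has $\nu$-mass at most $e^{-G/2}$. Choose a smooth function $0\le\chi\le1$, equal to one on $\mathcal K$ and zero outside this neighborhood, with $|\nabla\chi|\le\ell^C$.

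By the forward–backward decomposition [LZ], $\chi(\xi(t))-\chi(\xi(0))$ is half the sum of an increment of a forward martingale and an increment of a backward martingale. Each of these martingales has expected quadratic variation $2T\nu(|\nabla\chi|^2)$ on $[0,T]$. Doob's inequality gives, conditionally on the disorder,
$$
\mathbb E\sup_{t\le T}\chi(\xi(t))^2\le C\big(\nu(\chi^2)+T\nu(|\nabla\chi|^2)\big)\le\ell^CTe^{-G/2}.
$$
So $\xi$ avoids $\mathcal K$ up to time $T$ with the stated probability. Together with the first property in (1.6), this proves (5.1).

**(ii) Distant sites.** Let $|x|$ be the maximum-norm distance to the origin on the torus, and put $\langle x\rangle=T^8+|x|$. By Gaussian tail bounds, except with probability $e^{-T}$ we have, for all $x$, all $u$ and all $t\le T$,
$$
|B_x(t)|\le\langle x\rangle^{1/4},\qquad|V'_x(u)|\le(\langle x\rangle+|u|)^{1/4}.
$$
The process $\tilde\varphi=\varphi-\sqrt2B$ solves
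$$
\partial_t\tilde\varphi=\Delta\tilde\varphi+\sqrt2\Delta B-V'(\varphi)+f.
$$

Compare it with the barrier $C_0(1+t)\langle x\rangle^{1/4}$, whose Laplacian is at most $1$ for $t\le T$. At a first point of contact we have $|\varphi_x|\le\langle x\rangle$. Hence $\partial_t\tilde\varphi_x\le C\langle x\rangle^{1/4}$ there, with $C$ independent of $C_0$. For $C_0>C$ no contact can occur. In particular,
$$
\varphi_x(t)<\ell^{-1/4}|x|\qquad\text{for }|x|\ge T^8,\ t\le T. \tag{5.2}
$$

**(iii) The whole interface.** Put $Y(x)=\ell^{0.82}+\ell^{-1/4}|x|$. For every $z$ with $|z|<T^8$, apply step (i) with $y=Y(z)+2\ell^{3/4}$. Except with probability
$$
\ell^CT^{8d+1}e^{-G/2}+e^{-T}\le1/T,
$$
all these solutions exist and (5.2) holds.

Suppose that $\varphi$ touches $Y$ for the first time at a site $z$ and a time $t\le T$. By (5.2), $|z|<T^8$. Up to time $t$ we have $\varphi\le Y\le y$ on $\partial\Lambda(z,\ell)$. Initially $\varphi(0)=0\le\psi(0)$. The drift in (1.3) is increasing in the neighboring heights, so $\varphi\le\psi$ in $\Lambda(z,\ell)$ up to time $t$. Then (5.1) gives
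$$
\varphi_z(t)\le Y(z)+2\ell^{3/4}+1-\ell^{0.79}<Y(z),
$$
a contradiction. Hence $\varphi_0(t)\le\ell^{0.82}\le\bar f^{-1/2}$ for all $t\le T$. This proves (1.4).

**(iv) The velocity.** Let $N\le\bar T^{1/4}$ and $M=2\bar f^{-1/2}$. Call $j\in\mathbb N$ *good* if, conditionally on the disorder, the process started from the constant height $jM$ stays strictly below $(j+1)M$ up to time $\bar T$ with probability at least $1/2$.

By (1.4), a union bound over the sites and Markov's inequality, each $j$ is good with probability at least $1/2$. Vertical shifts act ergodically on white noise. So the good indices almost surely have density at least $1/2$.

Let $\sigma_j$ be the first time at which $\max\varphi=jM$. Suppose that $j$ is good and $\sigma_j$ is finite. By monotonicity and the strong Markov property, $\sigma_{j+1}-\sigma_j\ge\bar T$ with conditional probability at least $1/2$. The law of large numbers for bounded martingale differences then gives $\liminf\sigma_j/j\ge\bar T/4$ almost surely. The upper limit in (1.5) is therefore at most $4M/\bar T\le\bar T^{-1/2}$. $\diamondsuit$
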